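\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{theoremB*}{Theorem B}
\newtheorem*{theoremC*}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
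\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pg}{\widetilde{p}_g}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Normalized length, small spectral numbers, and the spectral genus conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong form of the spectral genus conjecture of Eriksson and Freixas i Montplet: an isolated hypersurface singularity in $n\geq 2$ variables with Milnor number $\mu$ has spectral genus at most $(\mu-1)/(n+1)!$. Equality holds exactly for ordinary double points and for the plane cusp. For $n\geq 3$ and $0<\beta<1$ we show that fewer than $\mu\beta^n/n!$ spectral numbers are at most $\beta$, which answers K.~Saito's question on dominating values in this range. The main step assembles a family of multiplier ideals into one ideal of a perfect ring and measures it by Faltings' normalized length. As an application, we obtain the predicted rate of decay of analytic torsion in degenerations with isolated singularities.
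\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f\colon(\C^n,0)\to(\C,0)$ have an isolated critical point, with $n\geq2$ and Milnor number $\mu\geq1$. The mixed Hodge structure on the cohomology of the Milnor fiber determines the \emph{spectrum} of $f$, a list of rational numbers $0<\alpha_1\leq\dots\leq\alpha_\mu<n$. In \cite{Sa83}, K.~Saito compared the counting function
\[
N(\beta)=\#\{j \mid \alpha_j\leq\beta\}
\]
with $\mu F_n(\beta)$, where
\[
F_n(\beta)=\operatorname{vol}\{u\in[0,1]^n \mid |u|\leq\beta\},\qquad |u|=u_1+\dots+u_n.
\]
Note that $F_n(\beta)=\beta^n/n!$ for $\beta\leq1$. Call $\beta$ \emph{dominating} for $f$ if $N(\beta)<\mu F_n(\beta)$. Saito asked which values are dominating; see \cite{AS20} for an account of the problem.

Two values have received most of the attention. For $n=2$, the value $1/2$ is dominating by Tomari's inequality for double points \cite{To93}. For $n\geq3$, the value $1$ corresponds to the conjecture of Durfee \cite{Du78} and Saito on the geometric genus, studied in \cite{Ne98,YZ06,KN14,KoN17,En17}; that endpoint is not our subject. For values below $1$, Kerner proposed a generalized Durfee bound and verified it in several cases, including Newton non-degenerate singularities with large diagrams \cite{Ke14}.

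In a related direction, Eriksson and Freixas i Montplet \cite{EF24} introduced the \emph{spectral genus}
\[
\pg=\sum_{\alpha_j<1}(1-\alpha_j)=\int_0^1N(\beta)\,d\beta .
\]
They showed that $\mu/(n+1)!-\pg$ governs the asymptotics of analytic torsion in a degeneration, and made the following prediction.

\begin{conjecture*}[\cite{EF24}, strong form]
We have $\pg\leq(\mu-1)/(n+1)!$.
\end{conjecture*}

They proved it for homogeneous singularities, for quasi-homogeneous or irreducible plane curves, and for generic singularities with large Newton polyhedra. They also asked whether equality occurs only for ordinary double points. Their weak form, $\pg<\mu/(n+1)!$, follows from the Durfee--Saito inequality in one more variable. They point out that they could not obtain the strong form from the known refinements of that inequality.

Our aim is to prove this conjecture. The method has a parallel in the work of Cai, Lee, Ma, Schwede and Tucker \cite{CLMST}. They express the $F$-signature as the normalized colength of a single ideal $I_\infty$ in a perfect ring, carry that description to mixed characteristic, and turn estimates for the colength into a bound on a topological invariant. We also attach to $f$ an ideal of a perfect ring and estimate its normalized colength. Only the equal characteristic tower is needed.

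Let $S$ be the local ring of $\C^n$ at the origin and $\m$ its maximal ideal. For $0<\beta<1$ we have $N(\beta)=\ell(S/\cJ(f^\beta))$, where $\cJ$ denotes the multiplier ideal. For $c<0$, define $\cJ(f^\beta\m^c)$ recursively as $\cJ(f^\beta\m^{c+1}):\m$. After reduction modulo $p$, we consider a small perturbation of
\[
I_\infty=\bigoplus_{u\in(\Z[1/p]\cap[0,1))^n}x^u\,\cJ\big(f^\beta\m^{\,n-\beta-|u|}\big)\ \subseteq\ \overline{\mathbb F}_p[[x_1,\dots,x_n]]_{\mathrm{perf}} .
\]
Its normalized colength is an average of colengths of multiplier ideals. On the other hand, it contains the $p$-th root of an ideal built from the derivatives of $f^{\lfloor\beta p\rfloor}$.

There is one obstacle. Counting these derivatives directly gives the multiplicity of an ideal on the hypersurface, which is larger than $\mu$. To remove the excess we replace the exponent $\lfloor\beta p\rfloor$ by a transcendental complex number and then send that number to infinity, where the Jacobian ideal appears. The outcome is the following inequality.

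\begin{theoremA*}[Theorem \ref{thm.Main}, Example \ref{ex.Homogeneous}]
For $0<\beta<1$,
\[
\int_{[0,1]^n}\ell\big(S/\cJ(f^\beta\m^{|u|-\beta})\big)\,du\ \leq\ \frac{\mu\beta^n}{n!}.
\]
Equality holds for every $\beta$ when $f$ is homogeneous.
\end{theoremA*}

The integrand has a convexity property which lets us compare the average with $N(\beta)$.

\begin{theoremB*}[Theorem \ref{thm.Dominating}, Corollary \ref{cor.Corank}, cf.\ \cite{Sa83,Ke14}]
Every $\beta$ with $0<\beta<\min\{1,(n-1)/2\}$ is dominating for $f$. If the Hessian of $f$ has corank at most $3$, then every $\beta$ with $0<\beta<(n-1)/2$ is dominating.
\end{theoremB*}

For $n\geq3$ this says that $\alpha_j>(n!\,j/\mu)^{1/n}$ whenever $\alpha_j<1$. Integrating a quantitative form of Theorem B gives the conjecture for $n\geq3$. For plane curves we use an exact formula instead.

\begin{theoremC*}[Theorem \ref{thm.SpectralGenus}, cf.\ \cite{EF24}]
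For every $n\geq2$ we have $\pg\leq(\mu-1)/(n+1)!$. Equality holds if and only if $f$ is an ordinary double point, or $n=2$ and $f$ is the cusp $A_2$.
\end{theoremC*}

The consequence for analytic torsion is Corollary \ref{cor.Torsion}. We do not resolve Saito's question for values above $1$ in general; see Section \ref{sec.Questions}.

\subsection*{Sources of the ideas}
Normalized length is due to Faltings \cite{Fa02}. The valuative estimate in Lemma \ref{lem.Cartier} is the standard one used to compare test ideals with multiplier ideals \cite{HY03}. The link between Frobenius roots and derivatives of powers of $f$ appears in \cite{ABL05}. Letting the exponent of $f^s$ tend to infinity is an elementary form of Kashiwara's study of $\cD[s]f^s$ \cite{Ka76}. Proposition \ref{prop.LowerBound} rests on a theorem of Ginsburg. The computation for curves is in the spirit of N\'emethi's use of Dedekind sums \cite{Ne98}.

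\section{Preliminaries}

We write $\ell$ for length. For a field $K$, put $S_K=K[x_1,\dots,x_n]_{(x_1,\dots,x_n)}$, with maximal ideal $\m$, and put $S=S_\C$.

\subsection{Spectrum and multiplier ideals}

\begin{notation}\label{not.Setup}
By finite determinacy we may assume that $f$ is a polynomial. Set $R=S/(f)$ and $J=(\partial_1f,\dots,\partial_nf)$, so that $\mu=\ell(S/J)$. Choose an affine open neighborhood $Y\subseteq\C^n$ of $0$ such that $X=V(f)\subseteq Y$ is smooth away from $0$. Fix a log resolution $\pi\colon Z\to Y$ of $f\m$ which is an isomorphism over $Y\setminus\{0\}$. For each exceptional prime divisor $E_i$, with valuation $v_i$, set
\[
a_i=v_i(f),\qquad m_i=v_i(\m)\geq1,\qquad d_i=1+\ord_{E_i}K_{Z/Y}.
\]
Fix a general linear form $t$, so that $v_i(t)=m_i$ for all $i$. Fix $\beta\in(0,1)$, and for real $c$ define
\begin{equation}\label{eq.Ic}
I(c)=\{g\in S\mid v_i(g)+d_i>\beta a_i+cm_i\text{ for all }i\},\qquad h(c)=\ell(S/I(c)).
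\end{equation}
\end{notation}

The ideals $I(c)$ have finite colength and decrease with $c$. Only finitely many occur for $c$ in a bounded interval. From the definition,
\begin{equation}\label{eq.Colon}
I(c+1):\m=I(c+1):t=I(c).
\end{equation}
As $\beta<1$, the strict transform of $X$ imposes no condition on multiplier ideals. Hence $I(c)=\cJ(f^\beta\m^c)$ for all $c$, with the convention of the introduction when $c<0$.

For an isolated singularity, the multiplicity of $\alpha\in(0,1)$ in the spectrum equals $\ell(\cJ(f^{\alpha-\epsilon})/\cJ(f^\alpha))$ for small $\epsilon>0$; see \cite{Bu03}. Therefore
\begin{equation}\label{eq.Budur}
h(0)=N(\beta).
\end{equation}

\subsection{Normalized length}

Let $\kappa$ be a perfect field of characteristic $p>0$. Put $A=\kappa[[x_1,\dots,x_n]]$, $A_e=A^{1/p^e}$ and $A_\infty=\bigcup_eA_e$. If $\mathfrak c\subseteq A_\infty$ is an ideal containing a power of $\m$, then its normalized colength is
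\begin{equation}\label{eq.NormLength}
\lambda_\infty(A_\infty/\mathfrak c)=\lim_{e\to\infty}p^{-ne}\,\ell_A\big(A_e/(\mathfrak c\cap A_e)\big);
\end{equation}
see \cite[Section 2.2]{CLMST}. It does not increase when $\mathfrak c$ is enlarged. Since $A_e$ is free of rank $p^{n(e-1)}$ over $A_1$, an ideal $V\subseteq A$ of finite colength satisfies
\begin{equation}\label{eq.Root}
\lambda_\infty(A_\infty/V^{1/p}A_\infty)=p^{-n}\ell(A/V).
\end{equation}
The monomials $x^u$ with $u\in\Omega:=(\Z[1/p]\cap[0,1))^n$ form an $A$-basis of $A_\infty$.

\begin{lemma}\label{lem.Assemble}
Let $(\mathfrak c(c))_{c\in\mathbb R}$ be a decreasing family of ideals of finite colength in $A$, with $\m\,\mathfrak c(c)\subseteq\mathfrak c(c+1)$ for all $c$. For any real $c_0$, the $A$-module
$\mathfrak c_\infty=\bigoplus_{u\in\Omega}x^u\,\mathfrak c(c_0-|u|)$
is an ideal of $A_\infty$, and
\[
\lambda_\infty(A_\infty/\mathfrak c_\infty)=\int_{[0,1]^n}\ell\big(A/\mathfrak c(c_0-|u|)\big)\,du .
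\]
\end{lemma}

\begin{proof}
Let $g\in\mathfrak c(c_0-|u|)$ and $\epsilon=p^{-e}$ with $e\geq1$. If $u_i+\epsilon<1$, then $x_i^\epsilon x^ug\in\mathfrak c_\infty$ because the family is decreasing. Otherwise $x_i^\epsilon x^ug=x^{u'}x_ig$ with $u'\in\Omega$ and $|u'|=|u|+\epsilon-1$, and
$x_ig\in\mathfrak c(c_0-|u|+1)\subseteq\mathfrak c(c_0-|u'|)$.
Thus $\mathfrak c_\infty$ is an ideal. It contains $\mathfrak c(c_0)$, hence a power of $\m$. The $e$-th term of \eqref{eq.NormLength} is a Riemann sum of mesh $p^{-e}$ for the stated integral, whose integrand is a step function of $|u|$.
\end{proof}

\subsection{The Cartier operator}

Every $z\in\kappa(x_1,\dots,x_n)$ has a unique expansion $z=\sum_wx^wz_w^p$ with $w\in\{0,\dots,p-1\}^n$. If $z\in S_\kappa$, then each $z_w\in S_\kappa$. Put $\Phi(z)=z_{(p-1,\dots,p-1)}$ and $w^*=(p-1,\dots,p-1)-w$. Then
\[
z_w=\Phi(x^{w^*}z)\qquad\text{and}\qquad\Phi(g^pz)=g\,\Phi(z).
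\]
The map $z\,dx\mapsto\Phi(z)\,dx$ is the Cartier operator on rational $n$-forms. It is given by the same formula in any local coordinates on any smooth birational model \cite[Section 1.3]{BK05}.

\begin{lemma}\label{lem.Cartier}
\begin{enumerate}
\item For every multi-index $\gamma$ we have $\Phi(g\,\partial^\gamma z)=(-1)^{|\gamma|}\Phi(z\,\partial^\gamma g)$.
\item Let $E$ be a prime divisor on a smooth birational model of $\mathbb A^n_\kappa$, with valuation $v$, and put $d=1+\ord_E(dx)$. Then $v(\Phi(z))+d\geq(v(z)+d)/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Phi\circ\partial_i=0$, so (1) follows from the Leibniz rule. For (2), choose coordinates $y$ at a general point of $E$ with $E=\{y_1=0\}$, and write $z\,dx=z'\,dy$. The coefficient of $(y_1\cdots y_n)^{p-1}$ in the expansion of $z'$ is the $p$-th power of a function of order at least $(v(z')-p+1)/p$ along $E$. Since $v(z')=v(z)+d-1$, this is the claim.
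\end{proof}

\subsection{Logarithmic lattices}

Let $Y'$ be a smooth complex variety, $E\subseteq Y'$ a smooth divisor, and $j\colon U=Y'\setminus E\to Y'$ the inclusion. Let $\cD$ be the sheaf of differential operators generated by $\cO_{Y'}$ and $T_{Y'}(-\log E)$, with its order filtration. A \emph{lattice} of a $\cD_U$-module $M$ is a coherent $\cD$-submodule of $j_*M$ which restricts to $M$. Its characteristic variety is the support, in the logarithmic cotangent bundle, of the graded module of a good filtration.

We use Ginsburg's characteristic cycle formula \cite{Gi86,Gi89} in the following form. See \cite{WZ21} for this language and \cite{Wu22} for a second proof.

\begin{theorem}[Ginsburg]\label{thm.Ginsburg}
If $M$ is a regular holonomic algebraic $\cD_U$-module, then the characteristic variety of any lattice of $M$ is the closure of the characteristic variety of $M$. In particular, its part lying over $E$ has dimension at most $\dim Y'-1$.
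\end{theorem}

\subsection{Specialization}

\begin{lemma}\label{lem.Specialize}
Let $\Gamma\subseteq\C$ be a subring and $\Gamma\to K$ a homomorphism to a field. If $g_1,\dots,g_r\in\Gamma[x]$ have images $\bar g_1,\dots,\bar g_r\in K[x]$, then
$\ell(S/(g_1,\dots,g_r))\leq\ell(S_K/(\bar g_1,\dots,\bar g_r))$.
\end{lemma}

\begin{proof}
After adding $\m^L$ to both ideals, the two lengths are the coranks of a matrix over $\Gamma$ and of its image over $K$. Rank cannot increase under specialization. Now take the supremum over $L$.
\end{proof}

\section{Ideals of derivatives of $f^s$}\label{sec.Derivatives}

In this section we attach two ideals to the derivatives of $f^s$ and estimate their colengths.
\begin{itemize}
\item The first uses only the operators $x^\delta\partial^\gamma$ with $|\delta|=|\gamma|$. Its colength is governed by a multiplicity $e$ on $X$ (Lemma \ref{lem.UpperBound} and Proposition \ref{prop.LowerBound}).
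\item The second uses all derivatives. For transcendental $s$ its colength is bounded in terms of $\mu$ (Lemma \ref{lem.Infinity}).
\end{itemize}
The two copies of $e$ cancel in Proposition \ref{prop.Key}, which is the only statement needed later.

\begin{notation}\label{not.Spread}
Let $e$ be the Hilbert--Samuel multiplicity of $\m JR$. Let $\fq$ be the ideal generated by $n-1$ general linear combinations of the $x_i\partial_jf$. Then $\fq R$ is a reduction of $\m JR$, and $\ell(R/\fq R)=e$ because $R$ is Cohen--Macaulay.

Choose a finitely generated subring $\Lambda\subseteq\C$ over which $f$, $t$, the generators of $\fq$, and the data $Y,\pi,E_i$ are defined. By generic flatness and base change, after localizing $\Lambda$ we may assume that the following hold for every homomorphism $\Lambda\to K$ to an algebraically closed field.
\begin{enumerate}
\item $Z_K\to Y_K$ is birational, $Z_K$ is smooth, and the $E_{i,K}$ are prime divisors with the same numbers $a_i$, $m_i=v_i(t)$ and $d_i$.
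\item For $-2\leq c\leq n$, the ideal $I_K(c)\subseteq S_K$ defined by \eqref{eq.Ic} has colength $h(c)$.
\item $\ell(S_K/((f)+\fq))=e$.
\end{enumerate}
Condition (2) involves only finitely many sheaves of the form $\pi_*\cO_Z(-D)$. Finally, fix $\alpha\in\C$ transcendental over the fraction field of $\Lambda$.
\end{notation}

For $|\gamma|=j\leq k$, the chain rule defines a polynomial
\[
P_{k,\gamma}(s)=f^{k-s}\,\partial^\gamma f^s\ \in\Lambda[s,x].
\]
Write $(\partial f)^\gamma=\prod_i(\partial_if)^{\gamma_i}$. Induction on $j$ shows that
\begin{equation}\label{eq.Symbol}
P_{k,\gamma}(s)\equiv s(s-1)\cdots(s-j+1)\,(\partial f)^\gamma f^{k-j}\pmod{f^{k-j+1}}.
\end{equation}
It also shows that $P_{k,\gamma}$ has degree at most $j$ in $s$, and that the coefficient of $s^j$ is $(\partial f)^\gamma f^{k-j}$. Moreover $P_{k,\gamma}(k)=\partial^\gamma(f^k)$.

\begin{definition}
Given $\Lambda\to K$ and $s\in K$, define ideals of $S_K$ by
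\[
\fa_k(s)=\sum_{|\gamma|\leq k}\m^{|\gamma|}P_{k,\gamma}(s),\qquad
\fb_k(s)=\sum_{|\gamma|\leq k}S_K\,P_{k,\gamma}(s).
\]
\end{definition}

Observe that $t^k\fb_k(s)\subseteq\fa_k(s)$.

\begin{lemma}\label{lem.UpperBound}
If $K$ is algebraically closed and $s(s-1)\cdots(s-k+1)\neq0$ in $K$, then
$\ell(S_K/\fa_k(s))\leq e\binom{k+n-1}{n}$.
\end{lemma}

\begin{proof}
Filter $S_K/\fa_k(s)$ by the powers of $f$, noting that $f^k\in\fa_k(s)$. For $1\leq j\leq k$, the quotient generated by $f^{k-j}$ is killed by $f$, and by $(\m J)^j$ in view of \eqref{eq.Symbol}. So its length is at most $\ell(S_K/((f)+\fq^j))$. As $\fq$ has $n-1$ generators, this is at most $e\binom{j+n-2}{n-1}$. Sum over $j$.
\end{proof}

\begin{lemma}\label{lem.Infinity}
We have $\ell(S/\fb_k(\alpha))\leq\mu\binom{k+n-1}{n}$.
\end{lemma}

\begin{proof}
The ideal $\fb_k(\alpha)$ is generated by the elements $\alpha^{-|\gamma|}P_{k,\gamma}(\alpha)$ of $\Lambda[\alpha^{-1}][x]$. Under the $\Lambda$-algebra map $\Lambda[\alpha^{-1}]\to\C$ with $\alpha^{-1}\mapsto0$, they specialize to the $(\partial f)^\gamma f^{k-|\gamma|}$, which generate an ideal containing $J^k$. Since $J$ is generated by a regular sequence, $\ell(S/J^k)=\mu\binom{k+n-1}{n}$. Apply Lemma \ref{lem.Specialize}.
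\end{proof}

Next we show that Lemma \ref{lem.UpperBound} is asymptotically exact in characteristic zero.

\begin{proposition}\label{prop.LowerBound}
As $k\to\infty$, we have $\ell(S/\fa_k(\alpha))\geq ek^n/n!-O(k^{n-1})$.
\end{proposition}

\begin{proof}
Let $Y'\to Y$ be the blow-up of the origin, $E$ its exceptional divisor, and $U=Y'\setminus E=Y\setminus\{0\}$. The vector fields $x_i\partial_j$ lift to $Y'$ and generate $T_{Y'}(-\log E)$. The $\cD_U$-module $M=\cO_U[1/f]f^\alpha$ is regular holonomic. Put
\[
\cF_k=F_k\cD\cdot f^\alpha\subseteq j_*M,\qquad \cF_{-1}=0 .
\]
Since $X\cap U$ is smooth and $\alpha\notin\Z$, we have $\cF_k|_U=\cO_Uf^{\alpha-k}$. Thus $\bigcup_k\cF_k$ is a lattice of $M$, and $(\cF_k)$ is a good filtration on it.

Let $\cK_k\subseteq\cF_k/\cF_{k-1}$ be the subsheaf of sections supported on $E$. Then $\bigoplus_k\cK_k$ is a coherent graded module on the logarithmic cotangent bundle. By Theorem \ref{thm.Ginsburg} its support has dimension at most $n-1$. The projectivized support is therefore a projective scheme of dimension at most $n-2$, and so
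\begin{equation}\label{eq.Torsion}
h^0(Y',\cK_k)=O(k^{n-2}).
\end{equation}

Since $n\geq2$, the global sections of $\cF_k$ lie in $\cO(Y)f^{\alpha-k}$. After localizing at the origin they form a module $\fg_kf^{\alpha-k}$ for an ideal $\fg_k\subseteq S$. We have $\fg_0=S$ and $f\fg_{k-1}\subseteq\fg_k$. An operator $x^\delta\partial^\gamma$ with $|\delta|=|\gamma|$ is a polynomial of degree at most $|\gamma|$ in the $x_i\partial_j$, so $\fa_k(\alpha)\subseteq\fg_k$. In particular $\fg_k$ has finite colength, and it suffices to bound this colength from below. We have
\begin{equation}\label{eq.Recursion}
\ell(S/\fg_k)=\ell(R/\fg_kR)+\ell(S/\fg_{k-1})-\ell\big((\fg_k:f)/\fg_{k-1}\big).
\end{equation}

If $g\in\fg_k:f$, then $gf^{\alpha-k+1}$ is a section of $\cF_k$ near $E$ which lies in $\cF_{k-1}$ away from $E$. Its class in $\cK_k$ vanishes only if $g\in\fg_{k-1}$. Hence the last length in \eqref{eq.Recursion} is $O(k^{n-2})$, by \eqref{eq.Torsion}.

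For a logarithmic vector field $\xi$ we have $\xi f\in\m J\cO_{Y'}$. The chain rule then gives
\[
f^{k-\alpha}\cF_k\subseteq\big((\m J)^k+(f)\big)\cO_{Y'} .
\]
Restrict to the strict transform of $X$, which is proper and birational over $X$. It follows that $\fg_kR$ lies in the integral closure of $(\m J)^kR$. The ring $R$ is reduced and excellent, so by Rees' theorem \cite[Chapter 9]{SH06} this closure lies in $(\m J)^{k-k_0}R$ for a fixed $k_0$ and all $k\geq k_0$. Thus
\[
\ell(R/\fg_kR)\geq ek^{n-1}/(n-1)!-O(k^{n-2}).
\]
Summing \eqref{eq.Recursion} over $k$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop.Key}
There is a constant $C$ with the following property. Let $\Lambda\to\kappa$ be a homomorphism to an algebraically closed field of characteristic $p$, and let $1\leq k<p$. Then the ideal
\[
V=\Big(\sum_{|\gamma|\leq k}\m^{|\gamma|}\partial^\gamma(f^k)\Big):t^k\ \subseteq S_\kappa
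\]
satisfies $\ell(S_\kappa/V)\leq\mu k^n/n!+Ck^{n-1}$.
\end{proposition}

\begin{proof}
Any ideal $\fa$ of finite colength in $S_K$ satisfies
\begin{equation}\label{eq.ColonLength}
\ell(S_K/\fa)=\ell\big(S_K/(\fa:t^k)\big)+\ell\big(S_K/(\fa+(t^k))\big).
\end{equation}
First apply this to $\fa_k(\alpha)\subseteq S$. Since $\fb_k(\alpha)\subseteq\fa_k(\alpha):t^k$, Proposition \ref{prop.LowerBound} and Lemma \ref{lem.Infinity} give
\[
\ell\big(S/(\fa_k(\alpha)+(t^k))\big)\geq(e-\mu)k^n/n!-C_1k^{n-1}
\]
for a constant $C_1$ and all $k\geq1$. Extend $\Lambda\to\kappa$ to $\Lambda[\alpha]$ by $\alpha\mapsto k$. By Lemma \ref{lem.Specialize}, the same lower bound holds for $\ell(S_\kappa/(\fa_k(k)+(t^k)))$.

Now apply \eqref{eq.ColonLength} to $\fa_k(k)\subseteq S_\kappa$, whose colon by $t^k$ is $V$. As $k!\neq0$ in $\kappa$, Lemma \ref{lem.UpperBound} applies, and we obtain
\[
\ell(S_\kappa/V)\leq e\binom{k+n-1}{n}-(e-\mu)\frac{k^n}{n!}+C_1k^{n-1}.
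\]
The right side is at most $\mu k^n/n!+Ck^{n-1}$ for a constant $C$ independent of $p$ and $k$.
\end{proof}

\section{Multiplier ideals via the perfection}

In this section we prove Theorem A. We place the $p$-th root of the ideal $V$ of Proposition \ref{prop.Key} inside an ideal of $A_\infty$ made from the $I(c)$, and then compare normalized colengths. We keep Notation \ref{not.Setup} and Notation \ref{not.Spread}.

For all large $p$ there is a homomorphism $\Lambda\to\kappa=\overline{\mathbb F}_p$. Fix one, and set
\[
k=\lfloor\beta p\rfloor,\qquad\theta=\max_i a_i/m_i,\qquad\epsilon=(n+\theta)/p .
\]
We assume $p$ is so large that $k\geq1$ and $\epsilon\leq1$. Note that $k<p$.

\begin{definition}
With $A=\kappa[[x_1,\dots,x_n]]$, put
\[
I_\infty=\bigoplus_{u\in\Omega}x^u\,I_\kappa(n-\beta-\epsilon-|u|)A\ \subseteq A_\infty .
\]
\end{definition}

By Lemma \ref{lem.Assemble} this is an ideal. Condition (2) of Notation \ref{not.Spread} and the substitution $u_i\mapsto1-u_i$ give
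\begin{equation}\label{eq.Iinfty}
\lambda_\infty(A_\infty/I_\infty)=\int_{[0,1]^n}h(|u|-\beta-\epsilon)\,du .
\end{equation}

\begin{proposition}\label{prop.Containment}
With $V$ as in Proposition \ref{prop.Key}, we have $V^{1/p}A_\infty\subseteq I_\infty$.
\end{proposition}

\begin{proof}
Let $z\in V$ and write $z=\sum_wx^wz_w^p$, so that $z^{1/p}=\sum_wx^{w/p}z_w$. We must show that $z_w\in I_\kappa(n-\beta-\epsilon-|w|/p)$ for each $w$.

Write $t^kz=\sum_\gamma g_\gamma\,\partial^\gamma(f^k)$ with $g_\gamma\in\m^{|\gamma|}$. By Lemma \ref{lem.Cartier}(1),
\[
t\,z_w=\Phi\big(x^{w^*}t^{p-k}\cdot t^kz\big)
=\sum_\gamma(-1)^{|\gamma|}\,\Phi\Big(f^k\,\partial^\gamma\big(x^{w^*}t^{p-k}g_\gamma\big)\Big).
\]
Each $\partial^\gamma(x^{w^*}t^{p-k}g_\gamma)$ lies in $\m^L$, where $L=n(p-1)-|w|+p-k$. Lemma \ref{lem.Cartier}(2) therefore gives, for every $i$,
\[
v_i(z_w)+m_i+d_i\geq\frac{ka_i+Lm_i+d_i}{p}.
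\]
Use $d_i>0$, then $\beta-1/p<k/p\leq\beta$ and $a_i\leq\theta m_i$. We get
\[
v_i(z_w)+d_i>\frac kp\,a_i+\Big(n-\frac{n+|w|+k}{p}\Big)m_i
\geq\beta a_i+\Big(n-\beta-\epsilon-\frac{|w|}{p}\Big)m_i ,
\]
as required.
\end{proof}

\begin{theorem}\label{thm.Main}
With notation as in Notation \ref{not.Setup},
\[
\int_{[0,1]^n}h(|u|-\beta)\,du\leq\frac{\mu\beta^n}{n!}.
\]
\end{theorem}

\begin{proof}
Combine \eqref{eq.Iinfty}, Proposition \ref{prop.Containment}, \eqref{eq.Root} and Proposition \ref{prop.Key}:
\[
\int_{[0,1]^n}h(|u|-\beta-\epsilon)\,du
\leq\lambda_\infty(A_\infty/V^{1/p}A_\infty)
=\frac{\ell(S_\kappa/V)}{p^n}
\leq\frac{\mu\beta^n}{n!}+\frac Cp .
\]
Let $p\to\infty$. Then $\epsilon\to0$, and the left side converges to the stated integral because $h$ is a step function on $[-2,n]$.
\end{proof}

\begin{example}\label{ex.Homogeneous}
Let $f$ be homogeneous of degree $\nu$, so that $\mu=(\nu-1)^n$. The blow-up of the origin is a log resolution, with $(a_1,m_1,d_1)=(\nu,1,n)$. Thus $h(|u|-\beta)$ counts the $w\in\Z_{\geq0}^n$ with $\sum_i(w_i+1-u_i)\leq\beta(\nu-1)$. Its integral over the cube is the volume of the simplex $\{y\in\mathbb R^n_{\geq0}\mid|y|\leq\beta(\nu-1)\}$, which is $\mu\beta^n/n!$. So Theorem \ref{thm.Main} is an equality.
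\end{example}

\section{Dominating values}

In this section we deduce Theorem B. The point is that $h$ is convex along the integers.

\begin{theorem}\label{thm.Dominating}
Let $0<\beta<\min\{1,(n-1)/2\}$. Then $N(\beta)<\mu\beta^n/n!$. If moreover $N(\beta)>0$, then
\begin{equation}\label{eq.Gap}
N(\beta)+\frac{n-1}{2}-\beta\leq\frac{\mu\beta^n}{n!}.
\end{equation}
\end{theorem}

\begin{proof}
We may assume $N(\beta)>0$, and it suffices to prove \eqref{eq.Gap}. By \eqref{eq.Colon},
\[
h(j)-h(j-1)=\ell\big(S/(I(j)+(t))\big),
\]
which is nondecreasing in $j$. Its value $\rho$ at $j=0$ is at least $1$, because $I(0)\neq S$ by \eqref{eq.Budur}. Hence $h(j)\geq h(0)+j\rho$ for all $j\in\Z$. Since $h$ is nondecreasing, it follows that
\[
h(c)\geq N(\beta)+\rho\lfloor c\rfloor\qquad\text{for all real }c.
\]
For $u$ uniform in the cube, $|u|-\beta$ has mean $n/2-\beta$ and its fractional part is uniform on $[0,1)$. So $\lfloor|u|-\beta\rfloor$ has mean $(n-1)/2-\beta>0$. Now apply Theorem \ref{thm.Main}.
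\end{proof}

For $n=2$ the bound $1/2$ cannot be raised. Indeed, let $f=x_1^\nu+x_2^\nu$ with $\beta\nu\in\Z$ and $\beta<1$. Then $N(\beta)=\binom{\beta\nu}{2}$, which exceeds $(\nu-1)^2\beta^2/2$ when $\beta>1/2$ and $\nu$ is large.

\begin{corollary}\label{cor.Corank}
If the Hessian of $f$ has corank at most $3$, then $N(\beta)<\mu F_n(\beta)$ for all $0<\beta<(n-1)/2$.
\end{corollary}

\begin{proof}
For $n\leq3$ this is Theorem \ref{thm.Dominating}, so let $n\geq4$. By the splitting lemma we may write $f=g(x_1,x_2,x_3)+x_4^2+\dots+x_n^2$. Adding a square preserves $\mu$ and shifts the spectrum by $1/2$. So $N_f(\beta)=N_g(\beta')$ with $\beta'=\beta-(n-3)/2<1$. If $\beta'\leq0$ there is nothing to prove. Otherwise $N_g(\beta')<\mu F_3(\beta')$ by Theorem \ref{thm.Dominating}.

Finally, $F_n(\beta)$ is the average of $F_3(\beta'+y)$ for a distribution of $y$ symmetric about $0$. The density $F_3'$ is unimodal and symmetric about $3/2>\beta'$. Hence $F_3(\beta'+y)+F_3(\beta'-y)\geq2F_3(\beta')$, and so $F_n(\beta)\geq F_3(\beta')$.
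\end{proof}

\section{Applications}

In this section we prove the spectral genus conjecture and record its consequence for analytic torsion. We begin with plane curves, where Theorem \ref{thm.Dominating} covers only half of the interval $(0,1)$.

\subsection{Plane curves}

Let $n=2$, and let $X$ have $b$ branches at the origin. Take for $\pi$ the minimal log resolution of $f\m$. It is a sequence of blow-ups of points $P$ on the strict transforms of $X$, starting with the origin. Let $\nu_P\geq1$ be the multiplicity of the strict transform at $P$, and let $\epsilon_P\in\{0,1,2\}$ be the number of exceptional curves through $P$. Put
\[
\sigma=\sum\frac{\gcd(a,a')^2}{aa'}>0 .
\]
Here the sum runs over the nodes of $(\pi^*X)_{\mathrm{red}}$, and $a,a'$ are the multiplicities in $\pi^*X$ of the two components through the node.

\begin{proposition}\label{prop.Curves}
We have $2(\mu-6\pg)=\sum_P(\nu_P+\epsilon_P-2)+b-1+\sigma$.
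\end{proposition}

\begin{proof}
Write $K=K_{Z/Y}$ and $\pi^*X=\widetilde X+G$, with $G=\sum_ia_iE_i$. Put $E=\sum_iE_i$, and let $r$ be the number of curves $E_i$. For $0<\beta<1$, set
\[
D=\lfloor\beta G\rfloor=\beta G-\Delta,\qquad\Delta=\sum_i\{\beta a_i\}E_i .
\]
We have $\pi_*\cO_Z(K)=\cO_Y$. By local vanishing \cite[Theorem 9.4.1]{La04}, $R^1\pi_*$ vanishes on $\cO_Z(K)$ and on $\cO_Z(K-D)$. So \eqref{eq.Budur} and Riemann--Roch give
\[
N(\beta)=\chi(\cO_D(K))=\tfrac12(K\cdot D-D^2).
\]
Since $G\cdot E_i=-\widetilde X\cdot E_i$ for all $i$,
\[
D^2=-\beta^2\,\widetilde X\cdot G+2\beta\,\widetilde X\cdot\Delta+\Delta^2 .
\]
Now integrate over $\beta$, using $\widetilde X\cdot E=b$ and the classical formulas
\[
\int_0^1\{a\beta\}\,d\beta=\frac12,\qquad
\int_0^1\{a\beta\}\{a'\beta\}\,d\beta=\frac14+\frac{\gcd(a,a')^2}{12aa'} .
\]
The result is
\[
12\pg=3K\cdot G-3K\cdot E+2\widetilde X\cdot G-3b-\tfrac32E^2-\tfrac12\sum_iE_i^2-\sigma .
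\]
The $E_i$ form a tree of smooth rational curves, so $\sum_iE_i^2=-2r-K\cdot E$ and $E^2=-2-K\cdot E$. Therefore
\[
12\pg=3K\cdot G+2\widetilde X\cdot G-K\cdot E+r+3-3b-\sigma .
\]
Let $\mathcal E_P$ be the total transform of the curve created by blowing up $P$. These classes are pairwise orthogonal with square $-1$, and
\[
K=\sum_P\mathcal E_P,\qquad G=\sum_P\nu_P\mathcal E_P,\qquad E=\sum_P(1-\epsilon_P)\mathcal E_P .
\]
Also $\widetilde X\cdot G=-G^2$. Hence
\[
12\pg=\sum_P(2\nu_P^2-3\nu_P-\epsilon_P+2)+3-3b-\sigma .
\]
Subtract this from twice Milnor's formula $\mu=\sum_P\nu_P(\nu_P-1)-b+1$ \cite[Section 10]{Mi68}.
\end{proof}

\subsection{The spectral genus conjecture}

\begin{theorem}\label{thm.SpectralGenus}
For every $n\geq2$ we have $\mu-(n+1)!\,\pg\geq1$. Equality holds if and only if $\mu=1$, or $n=2$ and $f$ is of type $A_2$.
\end{theorem}

\begin{proof}
If $\pg=0$ the statement is clear. Assume $\pg>0$, so that $\alpha_1<1$ and $\mu>1$.

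\emph{The case $n\geq3$.} On $(0,\alpha_1)$ we have $N(\beta)=0$. On $[\alpha_1,1)$, \eqref{eq.Gap} gives $\mu\beta^n/n!-N(\beta)\geq1-\beta$. At $\beta=\alpha_1$ it also gives $\mu\alpha_1^n/n!\geq1$. Integrating over $(0,1)$,
\[
\frac{\mu}{(n+1)!}-\pg\ \geq\ \frac{\mu\alpha_1^{n+1}}{(n+1)!}+\frac{(1-\alpha_1)^2}{2}
\ \geq\ \frac{\alpha_1}{n+1}+\frac{(1-\alpha_1)^2}{2}
\ \geq\ \frac1{n+1}-\frac1{2(n+1)^2}.
\]
Thus $\mu-(n+1)!\,\pg\geq\frac78\,n!>1$.

\emph{The case $n=2$.} Put $T=\sum_P(\nu_P+\epsilon_P-2)+b-1$. Each term of the sum is nonnegative: the origin has multiplicity $\nu\geq2$, and every later center has $\nu_P,\epsilon_P\geq1$. Since $\sigma>0$, Proposition \ref{prop.Curves} gives the strict inequality whenever $T\geq2$.

The origin contributes $\nu-2$. So $T\geq2$ if $\nu\geq4$, or if $\nu=3$ and $b\geq2$. Suppose $\nu=3$ and $b=1$. The last center in the minimal resolution of a singular branch lies on two exceptional curves. It contributes $1$, and again $T\geq2$.

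If $\nu=2$, then $f$ is of type $A_\mu$. For $\mu=2j-1$, the pairs $(\nu_P,\epsilon_P)$ are $(2,0)$ followed by $j-1$ copies of $(2,1)$, and $b=2$. For $\mu=2j$, these are followed by $(1,1)$ and $(1,2)$, and $b=1$. In both cases $T=j$. This leaves only $A_2$, which has spectrum $\{5/6,7/6\}$ and so $\mu-6\pg=1$.
\end{proof}

\subsection{Analytic torsion}

Let $\mathcal X$ be a complex manifold of dimension $n\geq2$ with a flat projective morphism to a disc. Assume that the morphism has $m$ critical points, all on the central fiber. Fix a K\"ahler form on $\mathcal X$ whose class is rational on the smooth fibers, and let $\tau(z)$ be the analytic torsion of $\cO_{\mathcal X_z}$. By \cite[Section 3]{EF24},
\[
(-1)^{n-1}\log\tau(z)=\sum_x\Big(\frac{\mu_x}{(n+1)!}-\widetilde p_{g,x}\Big)\log|z|^2+O\big(\log\log|z|^{-1}\big),
\]
where $x$ runs over the critical points. Each summand is at least $1/(n+1)!$ by Theorem \ref{thm.SpectralGenus}. This makes the following conditional statement of \cite{EF24} unconditional.

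\begin{corollary}\label{cor.Torsion}
For every $\epsilon>0$ we have $\tau(z)^{(-1)^{n-1}}=O\big(|z|^{2m/(n+1)!-\epsilon}\big)$ as $z\to0$.
\end{corollary}

\section{Further directions and questions}\label{sec.Questions}

\subsection*{Larger values}
The threshold $(n-1)/2$ arises in Theorem \ref{thm.Dominating} from averaging over the cube. The restriction $\beta<1$ arises because multiplier ideals see only the lowest piece of the Hodge filtration.

\begin{question}
Is every $\beta<(n-1)/2$ dominating, without a hypothesis on the corank?
\end{question}

See \cite{EF26} for higher Durfee--Saito conjectures in this direction.

\subsection*{Multiplicity}
For a homogeneous polynomial of degree $\nu$, one has $(n+1)!\,\pg=(\nu-1)(\nu-2)\cdots(\nu-n)$.

\begin{question}
Does every isolated singularity of multiplicity $\nu$ satisfy
$\mu-(n+1)!\,\pg\geq(\nu-1)^n-(\nu-1)(\nu-2)\cdots(\nu-n)$?
\end{question}

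The case $\nu=2$ follows from Theorem \ref{thm.SpectralGenus}.

\subsection*{Mixed characteristic}
Our argument lets $p$ tend to infinity, while the normalized length of \cite{CLMST} is also available on a perfectoid tower over $\Z_p$.

\begin{question}
Is there an analog of Theorem \ref{thm.Main} for hypersurfaces in $\Z_p[[x_2,\dots,x_n]]$, with big Cohen--Macaulay test ideals in place of multiplier ideals?
\end{question}

\end{document}
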